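\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\uR}{\underline R}
\newcommand{\uZ}{\underline Z}
\newcommand{\TF}{\mathrm{TF}}
\newcommand{\1}{\mathds 1}
\newcommand{\hs}{\hat\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ex}{ex}
\numberwithin{equation}{section}

\begin{document}

\title[The remainder in the Thomas-Fermi law]{The remainder in the Thomas-Fermi law for Born-Oppenheimer potential energy surfaces}
\author{Claude}
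\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Born-Oppenheimer energy of heavy atoms at distance $R$ differs from its Thomas-Fermi value by $O(R^{-\nu})$, where $\nu=(95+5\sqrt{73})/24\approx5.738$. The bound is uniform in the nuclear charges and holds in many-body Schr\"odinger theory and in Kohn-Sham theory. In reduced Hartree-Fock theory we show that this exponent is optimal: the energy has no limit as the charges tend to infinity, and it oscillates around the Thomas-Fermi value with an amplitude of exact order $R^{-\nu}$.
\end{abstract}

\maketitle

\section{Introduction}
Let $K$ nuclei with charges $\uZ=(z_1,\dots,z_K)$ be clamped at $\uR=(R_1,\dots,R_K)$, and put $Z=\sum_jz_j$ and $V(x)=\sum_jz_j|x-R_j|^{-1}$. We compare three models of the neutral molecule, all with two spin states. In Schr\"odinger theory the charges are integers, and the energy is the bottom of the spectrum of
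\[
H_N=\sum_{i=1}^N\Big(-\frac12\Delta_i-V(x_i)\Big)+\sum_{i<j}\frac1{|x_i-x_j|}\quad\text{on }\bigwedge^NL^2(\R^3;\mathbb C^2)
\]
for $N=Z$. In Kohn-Sham theory with the local density approximation it is the infimum of
\[
\tr\Big[\Big(-\frac12\Delta-V\Big)\gamma\Big]+D(\rho_\gamma)-\int g(\rho_\gamma),\qquad D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dxdy,
\]
over $0\le\gamma\le1$ with $\tr\gamma=Z$. We assume
\begin{equation}\label{g}
g\in C^1([0,\infty)),\qquad g(0)=0,\qquad 0\le g'(t)\le Ct^{1/3}.
\end{equation}
This covers Dirac's exchange term, and also reduced Hartree-Fock (rHF) theory, which is the case $g=0$. In Thomas-Fermi (TF) theory \cite{LS,Lieb} the energy is the minimum of $\frac3{10}(3\pi^2)^{2/3}\int\rho^{5/3}-\int V\rho+D(\rho)$ over $\rho\ge0$.

If $E$ denotes the energy in one of these models, its Born-Oppenheimer surface is
\[
D(\uZ,\uR)=E(\text{molecule})-\sum_jE(\text{atom of charge }z_j)+\sum_{i<j}\frac{z_iz_j}{|R_i-R_j|}.
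\]
We write $D^\TF$ for the TF surface. It increases with each charge, and Brezis and Lieb \cite{BL} proved that it has a finite limit $\Gamma(\uR)$ as the charges tend to infinity. For two nuclei at distance $R$ one has $\Gamma=D^\TF_\infty R^{-7}$.

Solovej \cite{Sol16} conjectured that, for homonuclear diatomic molecules in Schr\"odinger theory, the upper and lower limits of $D$ as $Z\to\infty$ are both $D_\infty^\TF R^{-7}+o(R^{-7})$ as $R\to0$. He also asked for the next correction. Samojlow \cite{Sam} obtained the leading term in rHF theory. Goto \cite{Goto} obtained it for Kohn-Sham models with any number of nuclei, with a remainder $O(R^{-7+\epsilon})$ for some small $\epsilon>0$. The recent preprints \cite{OAI} treat the excess charge, and the leading terms of the atomic conjectures of \cite{Sol16}, in Schr\"odinger theory.

There is a natural guess for the next correction. The total energy has terms of order $Z^{7/3}$, $Z^2$ and $Z^{5/3}$ \cite{FS,IS,Iv}, and the second of them cancels in $D$. Replacing $Z^{1/3}$ by $1/R$ suggests a Dirac-Schwinger term of order $R^{-5}$. We find a different exponent, namely
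\[
\nu=\frac{5\eta}{\eta-1}=\frac{95+5\sqrt{73}}{24}\approx5.738,\qquad\text{where }\eta=\frac{7+\sqrt{73}}2 .
\]
Let $R_{\min}=\min_{i\ne j}|R_i-R_j|$, and let $z_{\min}$ and $z_{\max}$ be the smallest and largest charges.

\begin{theorem}\label{thm1}
Consider Schr\"odinger theory, or Kohn-Sham theory with \eqref{g}. For $K\ge2$ and $\delta_0>0$ there is a constant $C$ such that
\[
\big|D(\uZ,\uR)-D^\TF(\uZ,\uR)\big|\le CR_{\min}^{-\nu}
\]
whenever $R_{\min}\le1$, $z_{\min}\ge\delta_0z_{\max}$ and $z_{\min}\ge CR_{\min}^{-3\nu/5}$. In particular,
\[
\limsup_{z_{\min}\ge\delta_0z_{\max},\ z_{\min}\to\infty}|D(\uZ,\uR)-\Gamma(\uR)|\le CR_{\min}^{-\nu}.
\]
\end{theorem}

This contains Solovej's conjecture. In the next statement, $D(z,R)$ refers to two nuclei of the same real charge $z$ at distance $R$.

\begin{theorem}\label{thm2}
Consider rHF theory, or more generally Kohn-Sham theory with a bounded $g$ satisfying \eqref{g}. There are $c,R_0>0$ such that for all $R\le R_0$
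\begin{align*}
\liminf_{z\to\infty}D(z,R)&\le D_\infty^\TF R^{-7}-cR^{-\nu},\\
\limsup_{z\to\infty}D(z,R)&\ge D_\infty^\TF R^{-7}+cR^{-\nu}.
\end{align*}
The exponent is also optimal for integer charges:
\[
\limsup_{R\to0}\ R^{\nu}\limsup_{\mathbb N\ni z\to\infty}|D(z,R)-D_\infty^\TF R^{-7}|>0 .
\]
\end{theorem}

Combining the two theorems gives the following.

\begin{corollary}
In rHF theory, $D(z,R)$ has no limit as $z\to\infty$ for any sufficiently small $R$. The difference between its upper and lower limits lies between $cR^{-\nu}$ and $CR^{-\nu}$.
\end{corollary}

\begin{remark}
The exponent comes from shell structure. At distance $r$ from a very heavy nucleus the screened potential is of order $r^{-4}$. About $r^{-2}$ states there belong to one shell, and the shells are $r^{-3}$ apart in energy. A neighbour at distance $R$ changes the potential by $(r/R)^\eta r^{-4}$. This equals the shell spacing when $r=R^{\eta/(\eta-1)}$, and the energy at stake is then $r^{-5}=R^{-\nu}$. The sign is positive for closed shells and negative for half-filled ones.
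\end{remark}

\begin{remark}
We do not prove that $\nu$ is optimal in Schr\"odinger theory or for Dirac's exchange term, because the proof of Theorem~\ref{thm2} needs a radial mean field. Nor do we prove that the limit fails to exist when $z$ runs through the integers only.
\end{remark}

Like \cite{Sam,Goto}, the proof of Theorem~\ref{thm1} rests on Solovej's induction over length scales \cite{Sol91,Sol03}. From \cite{OAI} we take the ideas of minimizing over all particle numbers, of allowing approximate ground states, and of conditioning on inexact observations of the electrons. We also use localization in Fock space \cite{Lewin} and Onsager's smearing of charges \cite{Ons}. The new points are an induction that reaches the precision $r^{-5}$ at every scale, and a bound on the van der Waals energy between the atomic cores that is uniform in their charges.

Shell oscillations of atomic energies were discussed by Englert and Schwinger \cite{ES}. Bjerg and Solovej \cite{BS} proved a periodicity in $z^{1/3}$ for the linear operator with the TF potential, and the phases in \eqref{Theta} below agree with theirs. For Theorem~\ref{thm2} we have to take self-consistency into account. This leads to an evolution equation for the phase in the variable $\log r$, which we study by Popov's frequency method \cite{Pop}.

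Section~\ref{sec2} sets up the variational problems and proves the initial estimate. Section~\ref{sec3} carries out the induction, and Section~\ref{sec4} proves Theorem~\ref{thm1}. The shell structure of rHF atoms is analysed in Section~\ref{sec5} and used in Section~\ref{sec6} to prove Theorem~\ref{thm2}.

\section*{Conventions}
Traces and densities include the sum over spin. We write $D(\cdot,\cdot)$ for the bilinear form with $D(f,f)=D(f)$, and $A_-=\max(-A,0)$. Put
\[
P(t)=\frac25\,\frac{2^{3/2}}{3\pi^2}\,t^{5/2},\quad\rho_\phi=P'(\phi),\quad h_\phi=-\frac12\Delta-\phi,\quad d(x)=\min_j|x-R_j|.
\]
Let $R\le1$, and let the nuclei be at least $R$ apart; $K=1$ is allowed. We call a potential $\phi$ \emph{admissible} if, with $c_S=81\pi^2/8$,
\begin{gather}
C^{-1}\le\phi/\min\{Z/d,d^{-4}\}\le C,\qquad|\partial^\alpha\phi|\le C_\alpha\phi\,d^{-|\alpha|},\tag{A1}\\
|d^4\phi/c_S-1|\le C(Z^{1/3}d)^{-1/2}+C(d/R)^{1/2}.\tag{A2}
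\end{gather}
The TF potentials $\phi$ of the molecule and $\phi_j$ of its atoms are admissible. This follows from the Sommerfeld bounds \cite[Sect.~5]{Sol03}, from $\max_j\phi_j\le\phi\le\sum_j\phi_j$ \cite[Thm.~3.4, Cor.~3.6]{Lieb}, and from interior estimates for $\Delta\phi=4\pi\rho_\phi$. We set
\[
\beta(x)=P''(c_S|x|^{-4})=\frac{18}{4\pi|x|^2}.
\]
The radial solutions of $\Delta u=4\pi\beta u$ are spanned by $|x|^{\eta-4}$ and $|x|^{3-\eta}$.

Constants, including those implied by $\lesssim$, may depend on $K$, on $g$ and on the constants in (A1) and (A2). A \emph{scale} is a number $r$ with $Z^{-1/3}\le r\le cR$, where $c$ is a sufficiently small constant. We always assume that scales exist.

Fix a radial function $\zeta$ which is $1$ on $|x|\le1$ and $0$ on $|x|\ge2$, with $\sqrt\zeta$ and $\sqrt{1-\zeta}$ smooth. Put $\zeta_t=\sum_j\zeta((x-R_j)/t)$.

\section{Properties of low-energy states}\label{sec2}
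Let $\phi$ be admissible, $\rho=\rho_\phi$ and $h=h_\phi$. We consider three problems.

\begin{itemize}
\item[(S)] The states $\omega$ are those on the fermionic Fock space that commute with the particle number and have bounded particle number. With $\hat\rho=\sum_i\delta_{x_i}$,
\[
\E(\omega)=\tr h\gamma_\omega+\int P(\phi)+\omega\big(D'(\hat\rho-\rho)\big).
\]
The prime means that the self-energies of the point charges are omitted.
\item[(M)] The states are the density matrices $\omega=\gamma$ with $\tr\gamma\le\int\rho$, and
\[
\E(\gamma)=\tr h\gamma+\int P(\phi)+D(\rho_\gamma-\rho)-\int g(\rho_\gamma).
\]
\item[(B)] Here $K=1$ and $g=0$. The functional is that of (M). The trace is unconstrained, and $\gamma$ is supported in the ball $d\le R^{5/7}$, with Dirichlet conditions.
\end{itemize}
In each case let
\[
X(\phi)=\inf\E,\qquad\ex(\omega)=\E(\omega)-X(\phi).
\]
In (S) we have $\ex(\omega)=\omega(\cH)$ for an operator $\cH\ge0$. In (M) and (B), our estimates on states concern only those with $\ex(\omega)\le1$.

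If $\phi$ is a TF potential, then $V=\phi+\rho\star|x|^{-1}$ and the TF energy is $-\int P(\phi)-D(\rho)$. The energies do not increase with the particle number. Hence in (M), $X(\phi)$ is the Kohn-Sham energy minus the TF energy. In (S) it is $\inf_N\inf\operatorname{spec}H_N$ minus the TF energy.

\begin{lemma}\label{weyl}
Let $\phi$ satisfy {\rm(A1)}, and put $\gamma^\phi=\1(h_\phi<0)$. Then
\[
|\rho_{\gamma^\phi}-\rho_\phi|\lesssim\phi/d+d^{-3}\quad\text{for }d\ge1/Z.
\]
If $Z^{-1/3}\le t\le1$, and $w$ is supported in $d\ge t$ with $|\partial^\alpha w|\le C_\alpha d^{-|\alpha|}$, then
\[
\Big|\tr w(h_\phi)_--\int wP(\phi)\Big|\lesssim t^{-5}.
\]
\end{lemma}

\begin{proof}
We use the local Weyl law \cite[Ch.~4, 5]{Iv}; see also \cite{IS,Sob}. Let $H$ be self-adjoint and bounded below. Suppose that it coincides with $-\hbar^2\Delta/2-W$ in $B(0,2)$, where $\hbar\le1$, $W\ge c$ and $|\partial^\alpha W|\le C_\alpha$. Then the density of $\1(H<0)$ is $\hbar^{-3}P'(W)+O(\hbar^{-2})$ uniformly in $B(0,1)$, and
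\[
\tr\psi H_-=\hbar^{-3}\int\psi P(W)+O(\hbar^{-1})\quad\text{for }\psi\in C_c^\infty(B(0,1)).
\]
We apply this after scaling on balls of radius comparable to $d$, with $\hbar\sim1/(d\sqrt\phi)$. The errors are $O(\phi/d)$ and $O(d\phi^{3/2})$.

On balls where $d^2\phi\lesssim1$ we argue directly. Let $(\epsilon_n,\psi_n)$ be the negative eigenpairs of $h_\phi$. The function $\sum c_n\cos(\sqrt{2|\epsilon_n|}\,s)\psi_n(x)$ is annihilated by $\partial_s^2+\Delta+2\phi$. Interior estimates for it and for its second $s$-derivative give $\sum|\psi_n|^2\lesssim d^{-3}$ and $\sum|\epsilon_n||\psi_n|^2\lesssim d^{-5}$. It remains to sum over a partition of unity.
\end{proof}

In (S) we smear the electrons. Let
\[
k=100\min\{Z,(Z/d)^{1/2},d^{-2}+d^{-1}\},
\]
and let $\mu_x$ be the uniform probability measure on $B(x,1/k(x))$. On this ball $k$ is comparable to $k(x)$, and (A1) gives
\begin{equation}\label{self}
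D(\mu_x)+\int_{B(x,1/k(x))}\frac{\rho(y)}{|x-y|}\,dy\lesssim k(x).
\end{equation}
We define
\[
\hs=\sum_i\mu_{x_i}-\rho,\qquad\sigma=\omega(\hs),\qquad u=\sigma\star|x|^{-1}.
\]
In (M) and (B) we put $\hat\rho=\rho_\gamma$ and $\hs=\sigma=\rho_\gamma-\rho$. In these two problems all terms that come from smearing or from fluctuations are absent.

\begin{lemma}[Initial step]\label{initial}
We have $\omega(D(\hs))\lesssim\ex(\omega)+Z^{5/3}$.
\end{lemma}

\begin{proof}
Let $r_1=Z^{-5/21}$, and let $\chi_1$ be a smooth cutoff which is $1$ for $d\le r_1$ and $0$ for $d\ge2r_1$. As a trial state we take $\gamma=\chi_1\gamma^\phi\chi_1$, or in (S) the quasi-free state with this density matrix. The IMS formula and Lemma~\ref{weyl} give $\tr h\gamma\le-\tr h_-+Cr_1^{-7}$.

For $d\ge1/Z$ we estimate $\rho_\gamma-\rho$ by Lemma~\ref{weyl}. For $d\le1/Z$ we use H\"older's inequality and the Lieb-Thirring bound $\int\rho_\gamma^{5/3}\lesssim Z^{7/3}$. This yields
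\[
D(\rho_\gamma-\rho)\lesssim\|\rho_\gamma-\rho\|_{6/5}^2\lesssim Z^{5/3},\qquad\tr\gamma\le\int\rho+CZ^{2/3}-cZ^{5/7}\le\int\rho .
\]
Exchange terms are negative, so $X(\phi)\le-\tr h_-+\int P(\phi)+CZ^{5/3}$.

Every state has $\tr h\gamma_\omega\ge-\tr h_-$, and this settles (B). In (M) we use in addition $\int g(\rho_\omega)\lesssim(\int\rho_\omega^{5/3})^{1/2}(\int\rho_\omega)^{1/2}\lesssim Z^{5/3}$, which follows from the Lieb-Thirring inequality. In (S), Newton's theorem and \eqref{self} give $D'(\hat\rho-\rho)\ge D(\hs)-C\sum_ik(x_i)$. Finally,
\[
\sum_ik(x_i)\lesssim\int k(\rho+\hs)\lesssim Z^{5/3}+\|\nabla k\|_2D(\hs)^{1/2},
\]
and $\|\nabla k\|_2^2\lesssim Z\log Z$.
\end{proof}

For a scale $r$ we measure the deviation from TF theory in the region $d>r$ by
\[
Q_r(\omega)=\int_{d>r}|\nabla u|^2+\omega(\|\hs\|_r^2),
\]
where $\|\tau\|_r=\sup\{\int f\tau: f\in C_c^\infty(\{d>r\}),\ \|\nabla f\|_2\le1\}$. This quantity is convex in $\omega$, non-increasing in $r$, and at most $C\omega(D(\hs))$. The Sobolev and Hardy inequalities give $\|u\|_{L^6(d>r)}^2\lesssim Q_r$, and $D(q\hs)\lesssim\|\hs\|_r^2$ for the cutoffs $q$ supported in $d>r$ that we use. Testing $\hs$ against a cutoff of $k$, we obtain
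\begin{equation}\label{Sr}
S_r:=\sum_{d(x_i)\ge3r/2}k(x_i)\lesssim r^{-5}+r^{-3/2}\|\hs\|_r .
\end{equation}

Let $\F_r$ be the class of functions $F$ which vanish at infinity and satisfy
\[
|\Delta F|\le Cr^{-5/2}\,\1(2r\le d\le Cr).
\]
Such functions obey $|F|\lesssim r^{-1/2}$ and $|\nabla F|\lesssim r^{1/2}d^{-2}$. Put $B_F=\int F(\hat\rho-\rho)$. The mean value formula gives $|B_F-\int F\hs|\lesssim r^{7/2}S_r$, and $\int F\sigma=-(4\pi)^{-1}\int u\Delta F$. Therefore
\begin{equation}\label{lin}
\Big|B_F-\int F\hs\Big|\lesssim r^{-3/2}+r^2\|\hs\|_r,\qquad|\omega(B_F)|\lesssim Q_r(\omega)^{1/2}+r^{-3/2}.
\end{equation}

\section{Screened potential estimates}\label{sec3}
We write $(r,A)\in\mathcal A$ if $Q_r(\omega)\le A(\ex(\omega)+r^{-5})$ for all states. In (M) and (B) this refers to the states with $\ex(\omega)\le1$. The result of this section is the following.

\begin{lemma}[Screened potential estimate]\label{screen}
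There is a constant $A$ such that $(r,A)\in\mathcal A$ for all scales $r$.
\end{lemma}

For a given scale $r$ we use the cutoffs
\[
a=\zeta_{2r},\qquad w_0=\chi_0^2=\zeta_{16r},\qquad w=\chi^2=1-w_0 .
\]
Expansion in spherical harmonics around each nucleus gives
\begin{equation}\label{multi}
\frac{a(x)w(y)}{|x-y|}=\sum_\alpha c_\alpha F_\alpha(x)G_\alpha(y),\qquad F_\alpha,G_\alpha\in\F_r,
\end{equation}
where $|c_\alpha|\lesssim2^{-\ell}$ for the terms of degree $\ell$, and $G_\alpha=0$ for $d\le16r$.

Fix a countable set of functions $E\in C_c^\infty(\R^3)$ which is dense in $\dot H^1$. We list the functions
\[
r^{-1/2}w_0,\qquad G_\alpha,\qquad c_Er^{-1/2}(1-a)E((x-R_j)/r)
\]
as $e_1,e_2,\dots$, in an order that does not depend on $r$ and in which the $G_\alpha$ of degree $\ell$ have index $O(1+\ell^2)$. The constants $c_E>0$ are chosen so that $|\nabla e_n|\lesssim r^{1/2}d^{-2}\1(d\ge2r)$ uniformly in $n$.

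A state of (S) is \emph{$r$-sharp} if it has a fixed particle number $N$ and, for each $n\le n_0$, the variable $\sum_ie_n(x_i)$ takes its values in an interval of length $n/r$. Here $n_0=n_0(N,Z,r)\ge1/r$ is so large that the $G_\alpha$ of index greater than $n_0$ contribute at most $1$ to $\sum_\alpha|c_\alpha|\sup|B_{F_\alpha}|\sup|B_{G_\alpha}|$. In (M) and (B) every state is called $r$-sharp.

\begin{lemma}[Iterative step]\label{iter}
There are constants $\lambda\ge64$ and $A_0$ with the following property. Suppose that $A_0Z^{-1/3}\le r\le R/A_0$, $A_0\le A\le r^{-1/10}$ and $(r,A)\in\mathcal A$. Then every $r$-sharp state with $\ex(\omega)\le r^{-6}$ satisfies
\[
Q_{\lambda r}(\omega)\le\lambda^{-6}A(\ex(\omega)+r^{-5}).
\]
\end{lemma}

We prepare the proof with three lemmas. The first says that making a state sharp costs little energy.

\begin{lemma}\label{measure}
Let $\omega$ be a state of {\rm(S)} with a fixed particle number. There is a mixture $\int\omega_y\,d\pi(y)$ of $r$-sharp states with the same distribution of positions as $\omega$, such that
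\[
\int\ex(\omega_y)\,d\pi(y)\le\ex(\omega)+Cr\big(r^{-5}+r^2Q_r(\omega)\big).
\]
\end{lemma}

\begin{proof}
Take a real $G\in C_c^\infty(-\frac12,\frac12)$ with $\int G^2=1$, and put
\[
\Pi_y=\prod_{n\le n_0}\Big(\frac rn\Big)^{1/2}G\Big(\frac rn\Big(\sum_ie_n(x_i)-y_n\Big)\Big).
\]
Define $\omega_y\,d\pi(y)=\omega(\Pi_y\cdot\Pi_y)\,dy$. We have $\int\Pi_y^2\,dy=1$ and $\int GG'=0$. Hence the IMS error is
\[
C\sum_n(r/n)^2\,\omega\Big(\sum_i|\nabla e_n(x_i)|^2\Big)\lesssim r\,\omega(S_r),
\]
and \eqref{Sr} applies.
\end{proof}

The energy of the inner part of a state is
\[
I_\phi(\omega)=\tr h\chi_0\gamma_\omega\chi_0+\int w_0P(\phi)+\omega\big(D'(w_0(\hat\rho-\rho))\big).
\]
In (M) and (B) the last term is replaced by $D(w_0\sigma)-\int g(w_0\rho_\gamma)$.

We next replace the outer part by a Fermi sea. Let $f$ be supported where $d$ is comparable to $r$, and let $\phi+f$ satisfy (A1). Let $\chi_1$ be the cutoff from the proof of Lemma~\ref{initial}, now with $r_1=r^{5/7}$. Put $\gamma_f=\chi\chi_1\gamma^{\phi+f}\chi_1\chi$, and write its density as $w\rho_{\phi+f}+\epsilon_f$. Lemma~\ref{weyl} gives $|\epsilon_f|\lesssim d^{-5}\1(d\ge16r)+d^{-6}\1(d\ge r_1)$. Together with the IMS formula it also gives
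\begin{equation}\label{sea}
\begin{gathered}
\tr h_{\phi+f}\gamma_f=-\int wP(\phi+f)+O(r^{-5}),\qquad D(\epsilon_f)\lesssim r^{-5},\\
r^{5/2}w_0\,(\epsilon_f\star|x|^{-1})\in\F_r,\qquad\int\epsilon_f\le-cr^{-15/7}.
\end{gathered}
\end{equation}

\begin{lemma}\label{glue}
Given $\omega$, there is a state $\tilde\omega$ with density matrix $\chi_0\gamma_\omega\chi_0+\gamma_f$ such that, with $\tau=\rho_{\gamma_f}-w\rho$,
\[
\E(\tilde\omega)\le I_\phi(\omega)+\tr h\gamma_f+\int wP(\phi)+2D(w_0(\rho_\omega-\rho),\tau)+D(\tau).
\]
In {\rm(M)} the trace constraint has to be checked separately.
\end{lemma}

\begin{proof}
In (M) and (B) this follows from $g'\ge0$. In (S), take the product of $\omega$ and the quasi-free state of $\chi_1\gamma^{\phi+f}\chi_1$ on an auxiliary Fock space. Restrict it to the algebra generated by the operators $c(\chi_0\psi)+c_{\rm aux}(\chi\psi)$, where $c$ and $c_{\rm aux}$ are anticommuting families of annihilation operators. These sums satisfy the canonical anticommutation relations because $\chi_0^2+\chi^2=1$.

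With $\gamma_0=\chi_0\gamma_\omega\chi_0$, the pair density of the resulting state is
\begin{multline}\label{pair}
(w_0\otimes w_0)\rho^{(2)}_\omega+\rho_{\gamma_0}\otimes\rho_{\gamma_f}+\rho_{\gamma_f}\otimes\rho_{\gamma_0}+\rho_{\gamma_f}\otimes\rho_{\gamma_f}\\
-\operatorname{Re}\tr_{\mathbb C^2}\big[(2\gamma_0+\gamma_f)(x,y)\gamma_f(y,x)\big].
\end{multline}
The last term has a non-positive integral against every positive definite kernel.
\end{proof}

For the lower bound put $\tilde\tau=(1-a)(\hs-\sigma)$ and $\mathcal V=\omega(D(\tilde\tau)-D(w_0\tilde\tau))$.

\begin{lemma}\label{lower}
Let $(r,A)\in\mathcal A$ with $1\le A\le r^{-1/10}$. Let $\omega$ be $r$-sharp with $\ex(\omega)\le r^{-6}$, and put $M=A(\ex(\omega)+r^{-5})$. If $\phi+e$ satisfies {\rm(A1)}, then
\begin{align*}
\E(\omega)\ge{}&I_\phi(\omega)+\int we(\rho_\omega-\rho)-\int w\big[P(\phi+e)-P(\phi)-e\rho\big]\\
&+D(\sigma)-D(w_0\sigma)+\mathcal V-C\big(r^{-5/2}M^{1/2}+rM\big).
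\end{align*}
Moreover, $|D(\sigma)-D(w_0\sigma)|+|\mathcal V|\lesssim M$.
\end{lemma}

\begin{proof}
The IMS error for the partition $\chi_0,\chi$ is $O(\omega(S_r))$. Lemma~\ref{weyl} gives
\begin{equation}\label{kin}
\tr h_{\phi+e}\chi\gamma_\omega\chi\ge-\int wP(\phi+e)-Cr^{-5}.
\end{equation}
This produces the two terms containing $e$, and it settles (B).

In (M), the trace constraint and \eqref{lin} give $\int_{d\ge16r}\rho_\omega\lesssim r^{-3}$. By the Lieb-Thirring inequality,
\[
\int\big[g(\rho_\omega)-g(w_0\rho_\omega)\big]\lesssim r^2\int(w\rho_\omega)^{5/3}+r^{-5}\le Cr^2\tr h_{\phi+e}\chi\gamma_\omega\chi+Cr^{-5}.
\]
So we multiply \eqref{kin} by $1-Cr^2$, which costs $O(r^{-5})$.

In (S) put $\delta=\hat\rho-\rho$ and $b=w_0(1-a)$. Then
\[
D'(\delta)-D'(w_0\delta)=2D(a\delta,w\delta)+\big[D'((1-a)\delta)-D'(b\delta)\big].
\]
In the bracket every pair of electrons has a non-negative weight. By Newton's theorem and \eqref{self}, the bracket is at least $D(\hs_{1-a})-D(\hs_b)-CS_r$, where $\hs_q=\sum_iq(x_i)\mu_{x_i}-q\rho$. For $q=1-a$ and for $q=b$, the function $|\hs_q-q\hs|$ is at most $Cr(\hs+\rho)$ and is supported in $3r/2\le d\le33r$. Its Coulomb energy is therefore $O(r^2\|\hs\|_r^2+r^{-5})$. Up to the stated error, the expectation of the bracket is thus at least
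\[
D((1-a)\sigma)-D(b\sigma)+\mathcal V .
\]

By \eqref{multi}, the remaining term is $\sum_\alpha c_\alpha B_{F_\alpha}B_{G_\alpha}$. Let $G_\alpha=e_n$ with $n\le n_0$. Almost surely $B_{G_\alpha}=\text{const}+(n/r)Y$, where $Y$ is an affine function of $B_{G_\alpha}$ truncated to $[-\frac12,\frac12]$. The multipliers $((1\pm Y)/2)^{1/2}$ split $\omega$ into two states of weight at least $1/4$. By the IMS formula both have excess $O(\ex(\omega)+r^{-5})$. We apply $(r,A)\in\mathcal A$ and \eqref{lin} to them and subtract. This gives $|\omega(B_{F_\alpha}Y)|\lesssim M^{1/2}$, so that
\[
|\omega(B_{F_\alpha}B_{G_\alpha})-\omega(B_{F_\alpha})\omega(B_{G_\alpha})|\lesssim(n/r)M^{1/2}.
\]
Summing over $\alpha$ and using \eqref{lin} again, we get $\omega(2D(a\delta,w\delta))=2D(a\sigma,w\sigma)$ up to the stated error. The terms containing $\sigma$ add up to $D(\sigma)-D(w_0\sigma)$.

The last assertion follows from $D(\sigma)-D(w_0\sigma)=\int uw\sigma-D(w\sigma)$ and $Q_r\le M$.
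\end{proof}

\begin{proof}[Proof of Lemma~\ref{iter}]
Consider a sequence of systems and states that satisfy the hypotheses with $A_0\to\infty$. We shall show that along a subsequence
\begin{equation}\label{gain}
\limsup Q_{\lambda r}(\omega)/M\le C\lambda^{-\sqrt{73}},\qquad M=A(\ex(\omega)+r^{-5}).
\end{equation}
Since $\sqrt{73}>6$, this proves the lemma.

Along the sequence, $\ex(\omega)+r^{-5}=o(M)$ and $Mr^7\to0$. We measure lengths in units of $r$, potentials in units of $(M/r)^{1/2}$ and energies in units of $M$. The nuclei then move infinitely far apart.

Take $e=\sum_je^j(\cdot-R_j)$ and $f=\sum_jf^j(\cdot-R_j)$ with fixed $e^j,f^j\in C_c^\infty(\R^3\setminus\{0\})$. These perturbations are $o(\phi)$. By (A2), $P''(\phi)$ converges to $\beta$ around each nucleus. In (M) the state $\tilde\omega$ satisfies the trace constraint, by \eqref{lin}, \eqref{sea} and $(rM)^{1/2}=o(r^{-15/7})$. We insert Lemmas~\ref{glue} and~\ref{lower} into $\E(\omega)-\E(\tilde\omega)\le\ex(\omega)$. With \eqref{lin} and \eqref{sea} this gives
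\begin{equation}\label{quad}
\int we\sigma-\frac12\int w\beta(e^2+f^2)+D(\sigma)-D(w_0\sigma+w\beta f)+\mathcal V\le o(1),
\end{equation}
where $\beta$ is centred at the nearest nucleus.

The identity $D(\sigma)-D(\sigma-\tau)=\int u\tau-D(\tau)$ shows that the terms before $\mathcal V$ depend only on $u$ in the region $d>2$. We may therefore replace $u$ by $(1-\zeta_1)u$, which is bounded in $\dot H^1(\R^3)$, and $\sigma$ by the corresponding charge. Along a subsequence,
\[
u=\sum_ju^j(\cdot-R_j)+v,\qquad v(\cdot+R_j)\rightharpoonup0\quad\text{for each }j,
\]
with fixed $u^j\in\dot H^1$. Put $\sigma^j=-\Delta u^j/4\pi$.

A charge $\tau$ with potential $v$ satisfies $4\pi w_0\tau=-\operatorname{div}(w_0\nabla v)+\nabla w_0\cdot\nabla v$. Near each nucleus, the last term is a fixed compact operator on $\dot H^{-1}$ applied to $\tau$. Hence
\[
D(\tau)-D(w_0\tau)\ge\frac1{8\pi}\int(1-w_0^2)|\nabla v|^2-o(1)
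\]
for the remainder $v$ above. The same inequality holds in expectation for $\tilde\tau$ and its potential $\tilde v$. Indeed, $\omega(D(\tilde\tau))$ is bounded, and $\int E(\cdot-R_j)\tilde\tau\to0$ in mean square for each $E$, by sharpness and \eqref{lin}. Passing to the limit in \eqref{quad}, we find
\begin{equation}\label{limit}
\sum_j\Psi_j(e^j,f^j)+\limsup\frac1{8\pi}\int(1-w_0^2)\big(|\nabla v|^2+\omega(|\nabla\tilde v|^2)\big)\le0,
\end{equation}
where
\[
\Psi_j(e,f)=\int we\sigma^j-\frac12\int w\beta(e^2+f^2)+D(\sigma^j)-D(w_0\sigma^j+w\beta f).
\]

Since $\Psi_j(\cdot,0)$ is bounded above, $w\sigma^j=w\beta f_*$ for some $f_*\in L^2(w\beta)$. By Hardy's inequality, $\Psi_j$ is continuous on $L^2(w\beta)\times L^2(w\beta)$. Clearly $\Psi_j(f_*,f_*)=0$. Thus \eqref{limit} forces the upper limit in it to vanish, and it forces $(f_*,f_*)$ to maximize $\Psi_j$. Variation in $f$ gives $f_*=-u^j$ where $w>0$. In other words,
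\[
\Delta u^j=18|x|^{-2}u^j\quad\text{for }|x|>32 .
\]
The component of degree $\ell$ of $u^j$ is therefore a multiple of $|x|^{-1/2-\sqrt{18+(\ell+1/2)^2}}$, and $\int_{|x|>\lambda}|\nabla u^j|^2\lesssim\lambda^{-\sqrt{73}}$. Finally, in the present units $Q_{\lambda r}$ is at most $C\int_{d>\lambda}(|\nabla u|^2+\omega(|\nabla\tilde v|^2))$. This proves \eqref{gain}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{screen}]
Lemma~\ref{initial} provides $A_1\ge A_0$ such that $(r,A_1)\in\mathcal A$ for $r\le A_0Z^{-1/3}$. We claim that, under the hypotheses of Lemma~\ref{iter},
\begin{equation}\label{step}
(\lambda r,(1+Cr)A)\in\mathcal A .
\end{equation}
In (M) and (B) this is immediate. In (S) we may fix the particle number, by convexity, and apply Lemma~\ref{measure}. If $\ex(\omega_y)\le r^{-6}$, we use Lemma~\ref{iter}. Otherwise
\[
Q_{\lambda r}(\omega_y)\le Q_r(\omega_y)\le A(1+r)\ex(\omega_y).
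\]
In both cases $Q_{\lambda r}(\omega_y)\le A(1+r)(\ex(\omega_y)+(\lambda r)^{-5})$. Averaging over $y$ gives \eqref{step}.

We iterate \eqref{step} along $r=\lambda^nA_0Z^{-1/3}\le cR$. If $c$ is small, the product of the factors $1+Cr$ is at most $2$, and $2A_1\le r^{-1/10}$. The intermediate scales are covered by the monotonicity of $Q_r$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec4}
By Lemmas~\ref{screen}, \ref{measure} and~\ref{lower}, for each scale $r$ there is an $r$-sharp state $\omega$ with
\begin{equation}\label{good}
\ex(\omega)\lesssim r^{-5},\qquad I_\phi(\omega)\le X(\phi)+Cr^{-5},\qquad|\omega(B_F)|\lesssim t^{-5/2}
\end{equation}
for all scales $t\le r$ and all $F\in\F_t$. Conversely, suppose that a state satisfies $|\omega(B_F)|\lesssim r^{-5/2}$ for all $F\in\F_r$ supported in $d\le64r$. Then Lemma~\ref{glue} with $f=0$ and \eqref{sea} give
\begin{equation}\label{refill}
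\E(\tilde\omega)\le I_\phi(\omega)+Cr^{-5},\qquad\tr\gamma_{\tilde\omega}\le\int\rho-cr^{-15/7}.
\end{equation}

In (S) we have to control the correlation between the multipole moments of different cores. Lemma~\ref{screen} does not bound their variances. The following weaker statement is enough.

\begin{lemma}\label{half}
Consider {\rm(S)} with a single nucleus at $0$. Let $Y$ be harmonic on $B(0,128r)$ with $|Y|\le r^{-1/2}$, and put $F=\zeta_{32r}Y$. Then
\[
\pm B_F\le C(\cH+r^{-5})^{1/2}.
\]
\end{lemma}

\begin{proof}
We work at a fixed particle number. Let $a_n=2^nr^{-5}$, and let $\Pi_n$ be the spectral projection of $\cH+r^{-5}$ for $[a_n,2a_n)$, $n\ge0$. By Schur's test it suffices to show
\begin{equation}\label{block}
\|\Pi_nB_F\Pi_m\|\lesssim a_n^{1/5}a_m^{3/10}=2^{-(n-m)/20}(a_na_m)^{1/4}\qquad(n\ge m).
\end{equation}
For $n\le m+1$ this follows from \eqref{lin} and Lemma~\ref{screen}.

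Let $n\ge m+2$, $t=a_n^{-1/5}$ and $\Pi=\sum_{l\le n}\Pi_l$. Split $F=F_1+F_2$, where $F_1=\zeta_{2t}(Y-Y(0))$ if $t\ge Z^{-1/3}$, and $F_1=0$ otherwise. Since $(r/t)^{3/2}F_1\in\F_t$,
\[
\|\Pi B_{F_1}\Pi\|\lesssim(t/r)^{3/2}a_n^{1/2}\le a_n^{1/5}a_m^{3/10}.
\]

For $F_2$ we use $|\nabla F_2|\lesssim r^{-3/2}$. In a state in the range of $\Pi$, the expected number of electrons in the support of $\nabla F_2$ is $O(t^{-3}+r^{1/2}a_n^{1/2})=O(a_n^{3/5})$. This follows from Lemma~\ref{screen} at scale $t$, or from Lemma~\ref{initial} if $t<Z^{-1/3}$. With $B=B_{F_2}$ we have, for all real $s$,
\[
0\le e^{isB}\cH e^{-isB}=\cH+is[B,\cH]+\frac{s^2}2\sum_i|\nabla F_2(x_i)|^2 .
\]
Optimizing in $s$ gives $\|\Pi[B,\cH]\Pi\|\lesssim r^{-3/2}a_n^{4/5}$. The two spectral intervals are at least $a_n/2$ apart. Hence $\|\Pi_nB\Pi_m\|\lesssim r^{-3/2}a_n^{-1/5}\le r^{-1/2}$, and \eqref{block} follows.
\end{proof}

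The next lemma says that, up to $O(r^{-5})$, the quantity $X(\phi)$ is a sum of contributions from balls of radius comparable to $r$ around the nuclei.

\begin{lemma}\label{local}
Let $\phi$ be admissible, let $\phi_j$ be admissible with the single nucleus $R_j$, and let $r$ be a scale for all of them. Assume that the problems are all of type {\rm(S)}, or all of types {\rm(M)} and {\rm(B)} with the same $g$. In $B(R_j,64r)$ put
\[
v_j=\phi-\phi_j,\qquad q_j=\Delta v_j-4\pi(\rho_\phi-\rho_{\phi_j}).
\]
Suppose that $|v_j|\le Cr^{-3}$, that $q_j=0$ for $d\le4Z^{-1/3}$, and that $\sum_{t\in2^\Z}\sup_{t\le d\le2t}|q_j|\le Cr^{-5}$. Then
\[
\Big|X(\phi)-\sum_jX(\phi_j)\Big|\lesssim r^{-5}.
\]
\end{lemma}

\begin{proof}
Let $w_j$ be the part of $w_0$ around $R_j$, and $\delta_j=\rho_\phi-\rho_{\phi_j}$. In $B(R_j,64r)$ we have $|\delta_j|\lesssim r^{-3}d^{-2}$. In particular, the hypothesis of \eqref{refill} is the same for the two backgrounds. Let $I_\phi^j$ be defined like $I_\phi$, with $w_j$ in place of $w_0$. Expanding, we find
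\[
I^j_\phi(\omega)-I_{\phi_j}(\omega)=-\int F(\rho_\omega-\rho_{\phi_j})+O(r^{-5}),\quad F=w_j\big(v_j+(w_j\delta_j)\star|x|^{-1}\big),
\]
and also $\int F\delta_j=O(r^{-5})$. We have $\Delta F=q_j$ for $d\le16r$, and $\Delta F=O(r^{-5})$ elsewhere. A dyadic decomposition of $\Delta F$ gives $F=\sum_tc_tt^{5/2}F_t$ with $F_t\in\F_t$ and $\sum|c_t|\lesssim r^{-5}$. So if $\omega$ satisfies \eqref{good} for $\phi$ or for $\phi_j$, then
\begin{equation}\label{swap}
|I^j_\phi(\omega)-I_{\phi_j}(\omega)|\lesssim r^{-5}.
\end{equation}
Furthermore, the multipole expansion between different cores gives
\begin{equation}\label{cross}
I_\phi(\omega)=\sum_jI_\phi^j(\omega)+\sum_{i<j}\sum_{\alpha,\alpha'}c^{ij}_{\alpha\alpha'}\,\omega\big(B_{w_iY_\alpha}B_{w_jY_{\alpha'}}\big).
\end{equation}
Here the $Y_\alpha$ are as in Lemma~\ref{half}, centred at the respective nuclei, and $\sum|c^{ij}_{\alpha\alpha'}|\lesssim r/R$.

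\underline{\it Upper bound.} Take atomic states satisfying \eqref{good}. Localize them to the disjoint balls $B(R_j,128r)$ by cutoffs equal to $1$ on $B(R_j,64r)$, and let $\omega$ be the product state. The expectations in \eqref{cross} factorize and are $O(r^{-5})$. Now \eqref{refill}, \eqref{swap} and \eqref{good} give $X(\phi)\le\sum_jX(\phi_j)+Cr^{-5}$.

\underline{\it Lower bound.} Let $\omega$ satisfy \eqref{good} for $\phi$. For each $j$ apply Lemma~\ref{glue} with the cutoff $w_j$ and the potential $\phi_j$. We obtain atomic states $\tilde\omega_j$ with
\[
X(\phi_j)+\ex(\tilde\omega_j)\le I_\phi^j(\omega)+Cr^{-5}.
\]
In (M) and (B) the double sum in \eqref{cross} is $O(r^{-5})$, and the proof is finished.

In (S) we use independent auxiliary spaces for different $j$. Since the $w_j$ have disjoint supports, the $\tilde\omega_j$ are the marginals of one state $\tilde\omega$ on the tensor product of the atomic Fock spaces. Let $\tilde B_{j\alpha}$ be the operator of Lemma~\ref{half} for the $j$-th atom and the function $Y_\alpha$. By construction, for $i\ne j$,
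\[
\omega\big(B_{w_iY_\alpha}B_{w_jY_{\alpha'}}\big)=\tilde\omega\big((\tilde B_{i\alpha}-b_{i\alpha})\otimes(\tilde B_{j\alpha'}-b_{j\alpha'})\big).
\]
The constants $b_{j\alpha}$ come from $\delta_j$ and from the error $\epsilon_0$ in \eqref{sea}, and they are $O(r^{-5/2})$. If $\pm A_i\le T_i$ for $i=1,2$, then $\pm A_1\otimes A_2\le T_1\otimes T_2\le\frac12(T_1^2\otimes1+1\otimes T_2^2)$. By Lemma~\ref{half}, the double sum in \eqref{cross} is therefore at least
\[
-C\frac rR\Big(r^{-5}+\sum_j\ex(\tilde\omega_j)\Big).
\]
We may assume $Cr/R\le1$, and the lower bound follows.
\end{proof}

\begin{lemma}\label{neutral}
In {\rm(S)}, suppose that $N=\int\rho$ is an integer. For every scale $r$, the infimum of $\E$ over states with at most $N$ electrons is at most $X(\phi)+Cr^{-5}$.
\end{lemma}

\begin{proof}
Take $\omega$ as in \eqref{good} and $\tilde\omega$ as in \eqref{refill}, so that $\ex(\tilde\omega)\lesssim r^{-5}$. By \eqref{pair} and sharpness, the variance of the particle number in $\tilde\omega$ is at most
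\[
\operatorname{Var}_\omega\Big(\sum_iw_0(x_i)\Big)+\int ww_0\rho_\omega+\tr\gamma_f\lesssim r^{-3}\qquad(f=0).
\]
Its mean is at most $N-cr^{-15/7}$. By Chebyshev's inequality, the sectors with at most $N$ electrons carry at least half of the weight. The claim follows because $\cH\ge0$ in the other sectors.
\end{proof}

It remains to estimate the influence of the other atoms in TF theory.

\begin{lemma}\label{TF}
Let $\phi$ and $\phi_j$ be the molecular and atomic TF potentials, and let $R=R_{\min}\ge Z^{-1/3}$. In $B(R_j,R/2)$,
\[
0\le\phi-\phi_j\lesssim R^{-\eta}(d+Z^{-1/3})^{\eta-4}.
\]
For $K=2$, $z_1=z_2=z$ and $r=R^{\nu/5}$, there is $a_0>0$ such that, locally uniformly in $x\in\R^3$,
\[
\lim_{R\to0}\lim_{z\to\infty}r^3(\phi-\phi_j)(R_j+rx)=a_0|x|^{\eta-4}.
\]
\end{lemma}

\begin{proof}
The function $v=\phi-\phi_j\ge0$ satisfies $\Delta v\ge4\pi P''(\phi_j)v$, and $v\lesssim R^{-4}$ on the boundary of the ball. The corresponding equation has a regular radial solution $y(z_j^{1/3}d)$, where $y$ is positive and increasing. By the Sommerfeld bounds, the coefficient in the equation for $y(t)$ is $18t^{-2}(1+O(t^{-1/2}))$. Levinson's theorem then shows that $y(t)/t^{\eta-4}$ has a positive limit at infinity. The first assertion follows from the comparison principle.

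For the second assertion we scale to $R=1$. The potentials increase with $z$, so $v$ has a limit $v_\infty\lesssim d^{\eta-4}$ near $R_j$. It is positive away from the nuclei by the strong maximum principle, because it is unbounded at the other nucleus. Near $R_j$ it satisfies $\Delta v_\infty=18d^{-2}(1+O(d^\eta))v_\infty$. Its spherical mean satisfies an equation of the same form, and so it is asymptotic to $a_0d^{\eta-4}$ with $a_0>0$.

Every limit of $t^{4-\eta}v_\infty(R_j+tx)$ as $t\to0$ solves $\Delta v=18|x|^{-2}v$ and is $O(|x|^{\eta-4})$ on $\R^3\setminus\{0\}$. Expansion in spherical harmonics shows that it is radial, so it equals $a_0|x|^{\eta-4}$. Finally, $R^{-\eta}r^{\eta-1}=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Take $R=R_{\min}$ and $r=cR^{\nu/5}$. By the assumption on $z_{\min}$, this is a scale. For TF potentials we have $q_j=0$, and Lemma~\ref{TF} gives $|v_j|\lesssim R^{-\eta}r^{\eta-4}\lesssim r^{-3}$. Hence Lemma~\ref{local} yields $X(\phi)-\sum_jX(\phi_j)=O(R^{-\nu})$. In Kohn-Sham theory the left side equals $D-D^\TF$. In Schr\"odinger theory it does so up to $O(r^{-5})$, by Lemma~\ref{neutral}.
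\end{proof}

\section{Shell structure in reduced Hartree-Fock theory}\label{sec5}
In this section all functions are radial. Integrals written without a measure are over $\R^3$, while $dx$ refers to the half-line. We write $f_r(x)=r^{-3}f(x/r)$, and $\phi_z$ is the TF potential of the atom of charge $z$.

We consider sequences of parameters $(r,L,z)$ with
\[
r\to0,\qquad r^{0.7}\le L\le r^{0.6},\qquad z\ge z_0(r).
\]
Here $z_0(r)$ is so large that all errors which vanish as $z\to\infty$ at fixed $r$ are negligible. We pass to subsequences without comment.

For $\psi\in C_c^\infty(0,\infty)$, let $X_\psi=X(\phi_z+\psi_r)$ be the minimum of problem (B) in the ball of radius $L$. For small $r$ this potential is admissible, with constants that do not depend on $\psi$. Lemma~\ref{local} with $K=1$, at a scale comparable to $r$, gives
\begin{equation}\label{apriori}
\limsup r^5|X_{\psi+f}-X_\psi|\le C\qquad\text{for }f\in C_c^\infty(0,\infty),
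\end{equation}
where $C$ depends only on the distance of the support of $f$ from the origin.

Problem (B) is convex and coercive. It has a minimizer $\gamma$ which is invariant under rotations of space and spin. Let $\tilde u$ be the potential that was called $u$ in Section~\ref{sec2}. Then $\gamma$ minimizes $\tr h_\Phi\gamma$ with $\Phi=\phi_z+\psi_r-\tilde u$. For radial functions, Lemmas~\ref{initial} and~\ref{screen} give
\begin{equation}\label{ubound}
\begin{aligned}
|\tilde u(x)|+\int_x^{2x}|\tilde u'|\,dy&\lesssim\min\{x^{-3},z^{5/6}x^{-1/2}\}&&\text{for }x\le cr^{0.98},\\
|\tilde u(x)|&\lesssim r^{-5/2}x^{-1/2}&&\text{for }x\ge r .
\end{aligned}
\end{equation}
So $r^3\tilde u(rx)$ converges locally uniformly to a function $u$ with $|u|\lesssim x^{-3}$. From now on $\sigma=-\Delta u/4\pi$.

Let $h_\ell$ be the radial part of $h_\Phi$ for angular momentum $\ell$. It occurs with multiplicity $2(2\ell+1)$. Put $\kappa=\sqrt{2c_S}=9\pi/2$, and parametrize $\ell+\frac12=\kappa b/r$. The normalized time measure on the classical orbit and its total mass are
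\[
dt_b=\frac{x^2\,\1(x<1/b)}{\pi\kappa\sqrt{1-b^2x^2}}\,dx,\qquad T_b=\frac1{4\kappa b^3}.
\]
We also set $\cL f(b)=2\int f\,dt_b$ and $dm=4\kappa^3b^4\,db$. Direct computation gives
\begin{equation}\label{abel}
\int\beta f_1f_2=\int_0^\infty4\kappa^2b\Big(\int f_1f_2\,dt_b\Big)db,\qquad|\cL f(b)|\lesssim b^{-5/2}\|\nabla f\|_2 .
\end{equation}

The function $p^2=2\phi_z-(\ell+\frac12)^2x^{-2}$ is positive exactly on an interval $(x_-,x_+)$, with $x_-\sim\ell^2/2z$ and $x_+\sim r/b$. Define
\begin{align*}
\Theta_\ell&=\frac1\pi\int_{x_-}^{x_+}\Big(p+\frac{\psi_r-\tilde u}p\Big)dx,\\
\theta_z(b)&=\frac2\pi\int_0^\infty\sqrt{2\phi_z}\,dx-\frac32+\frac2\pi\int_{x_-}^{x_+}\frac{\psi_r-\tilde u}p\,dx .
\end{align*}
As $z\to\infty$, the difference $\int_0^\infty\sqrt{2\phi_z}\,dx-\int_{x_-}^{x_+}p\,dx$ tends to $\frac{3\pi}2(\ell+\frac12)$. Indeed, the region where $\phi_z\sim z/x$ contributes $\pi(\ell+\frac12)$, and the region where $\phi_z\sim c_Sx^{-4}$ contributes $\frac\pi2(\ell+\frac12)$. In between, the integrand is $O(\ell^2x^{-2}\phi_z^{-1/2})$, which is negligible. Thus
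\begin{equation}\label{Theta}
\Theta_\ell=\tfrac12\theta_z(b)-\tfrac32\ell+o(1).
\end{equation}

By \eqref{ubound}, the region $x<\delta r$ contributes $O(\delta^2)+o(1)$ to $\theta_z(b)-\theta_z(b')$. After subtraction of integers, $\theta_z$ therefore converges locally uniformly to a continuous function $\theta$ with
\begin{equation}\label{thetadiff}
\theta(b)-\theta(b')=2\int(\psi-u)(dt_b-dt_{b'}).
\end{equation}

\begin{lemma}\label{WKB}
The following holds uniformly for $b$ in a compact subset of $(0,\infty)$ and $f$ in a bounded subset of $\dot H^1$. For bounded $n-\Theta_\ell$, the $n$-th eigenvalue of $h_\ell-f_r$ is
\[
\epsilon_n=\frac1{r^3T_b}\Big(n-\frac12-\Theta_\ell-\int f\,dt_b+o(1)\Big).
\]
For two such indices, the normalized eigenfunctions satisfy
\[
r^3|\langle y_n,f_ry_{n'}\rangle|=|\hat f_{n-n'}|+o(1),\qquad\hat f_k=\frac1{T_b}\int f\cos\Big(\frac{\pi k}{T_b}\int_0^xdt_b\Big)dt_b .
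\]
\end{lemma}

\begin{proof}
This is the WKB approximation \cite{Olver}. We check that the low regularity of $\tilde u$ and $f$ does no harm. For $\epsilon=O(r^{-3})$ the eigenvalue equation reads
\[
y''+\Big(p^2+2W+\frac1{4x^2}\Big)y=0,\qquad W=\psi_r-\tilde u+f_r+\epsilon .
\]
For $x\lesssim r$, the function $W$ obeys the first bound in \eqref{ubound}. For $x\lesssim x_-$ and for $r\lesssim x\le L$ we have $W=o(\ell^2x^{-2})$; here $L\le r^{0.6}$ is used.

Let $l_\pm=x_\pm\ell^{-2/3}$. Near $x_\pm$ we have $l_\pm^2W\to0$. So the coefficient of $y$ is negative outside $[x_--l_-,x_++l_+]$. The solution that satisfies the boundary condition at $0$ decays exponentially to the left of $x_-$, and on the length scale $l_-$ it converges to a multiple of the decaying Airy function. The same holds at $x_+$ for the solution that vanishes at $L$.

On $[x_-+Nl_-,x_+-Nl_+]$, with $N$ large, put $t=\int p\,dx$ and $Y=p^{1/2}y$. Then
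\[
Y_{tt}+(1+W_1+W_2)Y=0,\qquad W_1=\frac{2W}{p^2},\quad W_2=\frac{(p^{-1/2})''}{p^{3/2}}+\frac1{4x^2p^2}.
\]
By (A1), $\int|W_2|\,dt\lesssim N^{-3/2}+o(1)$. By \eqref{ubound} and the $H^1$ bounds, the supremum of $W_1$, its total variation and $\int W_1^2\,dt$ all tend to zero. Indeed, a dyadic interval around $x$ contributes $O(\min\{x,z^{-1/6}x^{1/2}\})$, the neighbourhood of $x_+$ contributes $O(r^{1/3})$, and the contribution near $x_-$ vanishes as $z\to\infty$.

The Pr\"ufer angle $\vartheta$ and the amplitude $A$ satisfy
\[
\vartheta_t=1+(W_1+W_2)\sin^2\vartheta,\qquad(\log A)_t=-\tfrac12(W_1+W_2)\sin2\vartheta .
\]
The oscillating terms containing $W_1$ are $o(1)$ after an integration by parts. Letting $N\to\infty$ slowly, we find that the solution from the left is a multiple of
\[
p^{-1/2}\Big(\sin\Big(\int_{x_-}^x(p+W/p)\,dy+\frac\pi4\Big)+o(1)\Big).
\]
There is a similar formula for the solution from the right. Sturm's oscillation theorem then gives $\int_{x_-}^{x_+}(p+W/p)\,dx=\pi(n-\frac12)+o(1)$ at $\epsilon=\epsilon_n$. After rescaling, $dx/p$ is $\pi r^3dt_b$ to leading order, and the first formula follows.

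The Airy regions and the forbidden regions contribute $o(1)$ to the norms and matrix elements. In the product of two sines, the term with the sum of the phases averages out. The term with their difference gives $\hat f_{n-n'}$.
\end{proof}

Let $U$ be the $1$-periodic function with $U(t)=t(1-t)/2$ on $[0,1]$. Put $\partial U(t)=\{U'(t)\}$ for $t\notin\Z$, and $\partial U(t)=[-\frac12,\frac12]$ for $t\in\Z$.

In channel $\ell$, the state $\gamma$ fills the lowest $n_\ell$ levels, where $n_\ell$ need not be an integer. Put $s_\ell=n_\ell-\Theta_\ell$. By Lemma~\ref{WKB}, the point $(\Theta_\ell+\frac12,s_\ell)$ lies within $o(1)$ of the graph of $\partial U$. By \eqref{Theta}, the phases of neighbouring channels differ by $\frac12+o(1)$ modulo $1$. We also have
\begin{equation}\label{dup}
U(t)+U(t+\tfrac12)=\tfrac12U(2t)+\tfrac18 .
\end{equation}
We group the channels in consecutive pairs, and let $s(b)$ be the weak-$*$ limit of $s_\ell+s_{\ell+1}$. It follows that
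\begin{equation}\label{incl}
s(b)\in\partial U(\theta(b))\quad\text{for almost every }b .
\end{equation}
For $f\in\dot H^1$ define
\[
\mathcal B(f)=\int_0^\infty\Big\{2\kappa^2b\int f^2dt_b+4\kappa^3b^4\big[U(\theta+\cL f)-U(\theta)-s\cL f\big]\Big\}db .
\]
The integrand is non-negative, by $U''\ge-1$ and the Cauchy-Schwarz inequality.

\begin{lemma}\label{response}
Let $f\in C_c^\infty(0,\infty)$, and let $u+v$ be the limit potential that belongs to $\psi+f$. Then $v\in\dot H^1$, the phase that belongs to $\psi+f$ is $\theta+\cL(f-v)$, and
\begin{multline*}
\limsup r^5(X_{\psi+f}-X_\psi)\\
\le-\int f(\sigma+\beta u)+\int\beta\Big(\frac{f^2}2-fv\Big)-\frac{\|\nabla v\|_2^2}{8\pi}-\mathcal B(f-v).
\end{multline*}
\end{lemma}

\begin{proof}
Put $\phi=\phi_z+\psi_r$, and let $\tilde u+\tilde v$ be the potential of the minimizer for $\phi+f_r$. Define
\[
\mathfrak e(F)=-\tr(h_\Phi-F)_--\tr(h_\Phi-F)\gamma\le0 .
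\]
Expanding the Coulomb term gives the exact identity
\begin{align*}
X_{\psi+f}-X_\psi={}&\mathfrak e(f_r-\tilde v)-\frac{\|\nabla\tilde v\|_2^2}{8\pi}-\int(\tilde u+\tilde v)(\rho_{\phi+f_r}-\rho_\phi)\\
&-\int f_r(\rho_\gamma-\rho_\phi)+\int\big[P(\phi+f_r)-P(\phi)-f_r\rho_\phi\big].
\end{align*}
Together with \eqref{apriori} and $\mathfrak e\le0$, it shows that $r^3\tilde v(r\,\cdot)$ is bounded in $\dot H^1$. The weak limit is $v$, and the formula for the phase follows. It remains to prove
\begin{equation}\label{eB}
\limsup r^5\mathfrak e(F_r)\le-\mathcal B(f-v)\qquad\text{if }F\rightharpoonup f-v\text{ in }\dot H^1 .
\end{equation}

We have $\mathfrak e=\sum_\ell2(2\ell+1)\mathfrak e_\ell$, and every $\mathfrak e_\ell$ is non-positive. So it is enough to treat $b$ in a compact set. Let $G(n,t)$ be the sum of the lowest $n$ eigenvalues of $h_\ell-tF_r$, interpolated linearly in $n$. Then
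\[
\mathfrak e_\ell=\int_0^1(1-t)\,\partial_t^2G(n_\ell,t)\,dt+\min_n\big[G(n,1)-G(n_\ell,1)\big].
\]
For integer $n$, perturbation theory gives
\[
\partial_t^2G=-2\sum_{i\le n<j}\frac{|\langle y_i,F_ry_j\rangle|^2}{\epsilon_j-\epsilon_i}.
\]
There are $k$ pairs with $j-i=k$. We keep finitely many of them, apply Lemma~\ref{WKB}, and then use Parseval's identity. With $\delta=\int F\,dt_b$ this gives
\[
r^3\partial_t^2G\le-2T_b\sum_{k\ge1}\hat F_k^2+o(1)=-\int F^2dt_b+\frac{\delta^2}{T_b}+o(1).
\]
By the eigenvalue formula, $r^3T_b$ times the minimum over $n$ equals
\[
-\tfrac12\delta^2-U(\Theta_\ell+\tfrac12+\delta)+U(\Theta_\ell+\tfrac12)+s_\ell\delta+o(1).
\]
Indeed, as a function of $\delta$ this expression vanishes at $0$, and its derivative is $n_\ell$ minus the integer nearest to $\Theta_\ell+\delta$. Consequently
\[
r^3\mathfrak e_\ell\le-\frac12\int F^2dt_b-\frac1{T_b}\big[U(\Theta_\ell+\tfrac12+\delta)-U(\Theta_\ell+\tfrac12)-s_\ell\delta\big]+o(1).
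\]
We add the channels in pairs, using \eqref{Theta} and \eqref{dup}. The sum $r^2\sum_\ell2(2\ell+1)$ becomes the integral $\int4\kappa^2b\,db$, and we obtain \eqref{eB}.
\end{proof}

\begin{lemma}\label{EL}
For all $f\in C_c^\infty(0,\infty)$,
\[
\int f(\sigma+\beta u)=\int s\,\cL f\,dm .
\]
\end{lemma}

\begin{proof}
Suppose that $f$ vanishes for $x\le\epsilon$, and let $t\in\R$. In $\mathcal B(tf-v)$ we keep only $b\le1/\epsilon$ and use $0\le U\le1/8$. By \eqref{abel},
\[
\mathcal B(tf-v)\ge\int\beta\Big(\frac{t^2f^2}2-tfv\Big)-t\int s\,\cL f\,dm-C_\epsilon(1+\|\nabla v\|_2).
\]
Lemma~\ref{response} and \eqref{apriori}, applied to $tf$, now give
\[
t\Big(\int f(\sigma+\beta u)-\int s\,\cL f\,dm\Big)\le C_\epsilon .
\]
The constant does not depend on $t$, so the expression in parentheses vanishes.
\end{proof}

We now take $\psi=0$, and regard $\theta$ and $s$ as functions of $\tau=-\log b$.

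\begin{lemma}\label{kernel}
If $\psi=0$, then $x^3u$, as a function of $\log x$, is the convolution of $s$ with an integrable kernel. Moreover,
\begin{equation}\label{flow}
\theta'=-J*s,\qquad s\in\partial U(\theta).
\end{equation}
The kernel $J$ is continuous and decays exponentially, and its Fourier transform has strictly positive real part.
\end{lemma}

\begin{proof}
Lemma~\ref{EL} says that
\[
-\Delta u+\frac{18}{x^2}u=\frac{8\kappa^2}\pi\int_0^{1/x}\frac{s(b)\,b^4}{\sqrt{1-b^2x^2}}\,db .
\]
This equation has exactly one solution with $|u|\lesssim x^{-3}$. The map from $s$ to $x^3u$, and the map \eqref{thetadiff} for a fixed ratio $b'/b$, are convolutions in the logarithmic variable with integrable kernels. To find their symbols we insert $s=b^{-\lambda}=e^{\lambda\tau}$. Put
\[
j(\lambda)=\int_0^1\frac{t^\lambda\,dt}{\sqrt{1-t^2}}=\frac{\sqrt\pi}2\,\frac{\Gamma(\frac{\lambda+1}2)}{\Gamma(\frac{\lambda+2}2)},\qquad\text{so that}\quad j(\lambda)j(\lambda+1)=\frac\pi{2(\lambda+1)} .
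\]
Then $u$ is a positive multiple of $j(4-\lambda)x^{\lambda-3}/(12+5\lambda-\lambda^2)$. The integration in \eqref{thetadiff} produces a factor $j(\lambda-1)$, and differentiation in $\tau$ produces a factor $\lambda$. This gives \eqref{flow} with
\[
\hat J(\lambda):=\int J(t)e^{-\lambda t}dt=\frac{c\,j(4-\lambda)}{j(\lambda)(\eta-1-\lambda)(\eta-6+\lambda)},\qquad c>0 .
\]
This function is analytic and $O((1+|\lambda|)^{-2})$ for $|\operatorname{Re}\lambda|\le1$. Hence $J$ is continuous and decays exponentially.

Clearly $\hat J(0)>0$. For $y>0$ put $A(t)=\arctan(y/t)$ and $\alpha(t)=-\arg j(t+iy)$. The product formula for the Gamma function gives
\[
\alpha(t)=\sum_{n\ge0}(-1)^nA(t+1+n)=\int_0^\infty\frac{e^{-(t+1)x}\sin(yx)}{x(1+e^{-x})}\,dx .
\]
The series shows that $\alpha\ge0$ and $\alpha(0)+\alpha(1)=A(1)$. The integral shows that $\alpha(4)\le\alpha(1)$, because the difference is the sine transform of the positive decreasing function $(1-e^{-3x})/(x(e^{2x}+e^x))$. Therefore
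\[
\arg\hat J(iy)=\alpha(0)+\alpha(4)+A(\eta-1)-A(\eta-6)
\]
lies in $[-A(\eta-6),A(1)]$, which is contained in $(-\frac\pi2,\frac\pi2)$.
\end{proof}

The constant solutions of \eqref{flow} have $s=0$, and hence $u=0$. They are $\theta\in\frac12+\Z$, which corresponds to closed shells, and $\theta\in\Z$, which corresponds to half-filled shells at the Fermi level.

\begin{lemma}\label{popov}
Every non-constant solution of \eqref{flow} tends to a point of $\frac12+\Z$ as $\tau\to-\infty$, and to a point of $\Z$ as $\tau\to+\infty$. The convergence is uniform among the solutions with $\theta(0)=\frac14$.
\end{lemma}

\begin{proof}
Modulo integers, the solutions form a translation invariant set. It is compact for locally uniform convergence of $\theta$ and weak-$*$ convergence of $s$. We have $U(\theta)'=s\theta'$ almost everywhere. So for $I=[\tau_1,\tau_2]$ and $s_I=s\1_I$,
\begin{equation}\label{lyap}
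U(\theta(\tau_1))-U(\theta(\tau_2))=\langle s_I,J*s_I\rangle+\langle s_I,J*(s-s_I)\rangle .
\end{equation}
The last term is bounded by $\int|tJ(t)|\,dt$. It tends to zero if $\tau_2-\tau_1\to\infty$ and both translates $s(\cdot+\tau_i)$ tend weakly to zero. By Lemma~\ref{kernel}, the first term on the right is at least $c_G\|G*s_I\|_2^2$, with $c_G>0$, for every $G$ whose Fourier transform is in $C_c^\infty$.

It follows that $G*s\in L^2(\R)$ for all such $G$. Hence $s(\cdot+\tau)\rightharpoonup0$ as $\tau\to\pm\infty$. All limits of translates are therefore constant solutions, and $\theta$ converges at both ends to points of $\frac12\Z$. If $s\ne0$, then \eqref{lyap} gives $U(\theta(-\infty))>U(\theta(+\infty))$. Since $U(\frac12)=\frac18$ and $U(0)=0$, the first assertion follows.

Suppose that the convergence is not uniform. Then there are $\delta\in(0,\frac14)$, solutions $\theta_n$ with $\theta_n(0)=\frac14$, and times $|T_n|\to\infty$ such that $\theta_n(T_n)$ has distance $\delta$ from $\frac12\Z$. Both $\theta_n$ and $\theta_n(\cdot+T_n)$ converge, along a subsequence, to non-constant solutions. Between $0$ and $T_n$ we can then choose $\tau_1<\tau_2$, depending on $n$, such that
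\[
\tau_2-\tau_1\to\infty,\quad s_n(\cdot+\tau_i)\rightharpoonup0,\quad U(\theta_n(\tau_1))\to0,\quad U(\theta_n(\tau_2))\to\tfrac18 .
\]
This contradicts \eqref{lyap}.
\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec6}
It suffices to treat $g=0$. Indeed, a bounded $g$ satisfies $g(t)\lesssim\min\{t,1\}$. The trace constraint, \eqref{lin} and Lemma~\ref{screen} at the scale $cR$ then give $\int g(\rho_\gamma)\lesssim R^{-3}$ for approximate minimizers. So $g$ changes $D(z,R)$ by $O(R^{-3})$.

\medskip
{\bf (Step 1)}: Reduction to a perturbed atom. Let $R\to0$ and $r=R^{\nu/5}$, and consider a sequence $(r,L,z)$ as in Section~\ref{sec5}. For large $M$ put
\[
\psi(x)=a_0x^{\eta-4}\big(1-\zeta(x/\epsilon)\big)\zeta(x/100M),
\]
where $a_0$ is the constant of Lemma~\ref{TF} and $\epsilon=\epsilon(M)$ is small.

We apply Lemma~\ref{local} at the scale $Mr$ to the molecular TF potential and to two copies of $\phi_z+\psi_r$. By Lemma~\ref{TF},
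\[
r^3|v_j|\lesssim\epsilon^{\eta-4}+o(1).
\]
The function $q_j$ is supported in the support of $\psi_r$, and
\[
r^5q_j(R_j+rx)=-\Delta\psi+18|x|^{-2}\psi+o(1).
\]
In $|x|\le64M$, the main term vanishes outside $\epsilon\le|x|\le2\epsilon$, and there it is $O(\epsilon^{\eta-6})$. Since $\eta>6$, we can choose $\epsilon$ so that the hypotheses of Lemma~\ref{local} hold with constants independent of $M$. The same lemma compares the free atom with the atom in the ball of radius $L$. We obtain
\begin{equation}\label{reduce}
\limsup\big|R^\nu\big(D(z,R)-D_\infty^\TF R^{-7}\big)-2r^5(X_\psi-X_0)\big|\le CM^{-5}.
\end{equation}
As $M\to\infty$, the function $\cL\psi$ converges uniformly on $[1,2]$ to a positive multiple of $b^{1-\eta}$. In particular, its limit is not constant.

Below, $\theta$ is the limit phase of the unperturbed atom, and
\[
\mathcal Q(v)=\frac{\|\nabla v\|_2^2}{8\pi}+\frac12\int\beta v^2 .
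\]

\medskip
{\bf (Step 2)}: Half-filled shells. Suppose that $\theta\equiv0$, so that $s=u=0$. Lemma~\ref{response} and \eqref{abel} give
\[
\limsup r^5(X_\psi-X_0)\le-\mathcal Q(v)-\int U(\cL\psi-\cL v)\,dm .
\]
If $\mathcal Q(v)$ is small, then $\cL v$ is uniformly small on $[1,2]$, and the last integral is bounded away from zero. So the right side is at most $-c$, with $c>0$ independent of $M$ for large $M$.

\medskip
{\bf (Step 3)}: Closed shells. Suppose that $\theta\equiv\frac12$, so that again $s=u=0$. The perturbed atom has potential $v\in\dot H^1$ and phase $\theta_1=\frac12+\cL(\psi-v)$. Let $s_1$ and $\mathcal B_1$ be the corresponding quantities.

For large $b$ we have $s_1=\cL v$ and $\frac18-U(\theta_1)=\frac12(\cL v)^2$. Since $\int(\cL v)^2dm\le\int\beta v^2$, all the integrals below converge. For the same reason Lemma~\ref{EL} extends by density to $f=v$, and it gives
\[
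\int s_1\cL v\,dm=2\mathcal Q(v).
\]
We apply Lemma~\ref{response} to the perturbed atom, with $f=-\psi$ and with $-v$ in place of $v$. Using Lemma~\ref{EL} and \eqref{abel}, we find
\begin{align*}
\limsup r^5(X_0-X_\psi)&\le-\mathcal Q(v)+\int s_1\cL v\,dm-\int\big[\tfrac18-U(\theta_1)\big]dm\\
&=\mathcal Q(v)-\int\big[\tfrac18-U(\theta_1)\big]dm .
\end{align*}
On the other hand, $\mathcal B_1(v)\ge0$ gives
\[
\int\big[U(\tfrac12+\cL\psi)-U(\theta_1)\big]dm\ge2\mathcal Q(v)-\frac12\int\beta v^2\ge\mathcal Q(v).
\]
Combining the two inequalities, we get
\[
\liminf r^5(X_\psi-X_0)\ge\int\big[\tfrac18-U(\tfrac12+\cL\psi)\big]dm\ge c,
\]
again with $c>0$ independent of $M$ for large $M$.

We fix $M$ so large that $CM^{-5}\le c/2$ in \eqref{reduce}. Then, along a subsequence, $R^\nu(D-D_\infty^\TF R^{-7})$ is eventually at most $-c$ if $\theta\equiv0$, and eventually at least $c$ if $\theta\equiv\frac12$.

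\medskip
{\bf (Step 4)}: Both cases occur. Let $R_n\to0$ be any sequence, and put $r_n=R_n^{\nu/5}$ and $L_n=r_n^{2/3}$. For fixed $n$ and $b$, the phase $\theta_z(b)$ of the unperturbed atom depends continuously on $z$. This is because strict convexity of the Coulomb term makes $\tilde u$ continuous in $z$ with values in $\dot H^1$. The phase tends to infinity with $z$: its first term is a positive multiple of $z^{1/3}$, and its last term is $O(\log z)$ by \eqref{ubound}.

Given $T\in\R$, we can therefore choose arbitrarily large $z_n$ with $\theta_{z_n}(e^{-T})\in\frac14+\Z$. The limit is a solution of \eqref{flow} which takes the value $\frac14$ at $\tau=T$. By Lemma~\ref{popov}, these solutions converge locally uniformly, modulo $1$, to $\frac12$ as $T\to+\infty$ and to $0$ as $T\to-\infty$. A diagonal argument gives a subsequence of $(R_n)$, with charges $z_n$ as large as we please, for which $\theta\equiv\frac12$. It gives another one for which $\theta\equiv0$.

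If one of the first two inequalities of the theorem, with the constant $c/2$, failed along a sequence $R_n\to0$, this would contradict Step 2 or Step 3.

For the last assertion, start from any $R_n\to0$ and arbitrarily large integers $z_n$. By Lemma~\ref{popov}, the limit phase converges to a point of $\frac12\Z$ as $\tau\to-\infty$. Replace $r_n$ by $e^{-T}r_n$, keeping $L_n$ and $z_n$, and let $T\to\infty$ slowly through the integers. We obtain a sequence with integer charges for which $\theta\equiv0$ or $\theta\equiv\frac12$. Steps 2 and 3 complete the proof. \qed

\end{document}
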